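# Homomorphisms to braid groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an irreducible homomorphism from the fundamental group of a smooth quasi-projective variety to a braid group is, modulo the center, of one of three kinds. It has virtually cyclic image, or it comes from a map to a curve, or it is the monodromy of one of finitely many algebraic families of configurations or their complex conjugates. We deduce a recursive classification of homomorphisms $B_n\to B_m$ for all $n$ and $m$, which also holds for every finite index subgroup of $B_n$. For homomorphisms between pure braid groups the classification is completely explicit.

## 1. Introduction

Write $B_n$ for the $n$-strand braid group. The classification of all homomorphisms $B_n\to B_m$ is asked for in [Fa, Question 2.2] and [K3, Problem 2.7]. Chen, Kordek, and Margalit [CKM] carried it out for $n\ge5$ and $m\le 2n$. They proposed to treat larger $m$ recursively, by cutting a homomorphism into irreducible pieces. De Pool, Huxford, Minahan, and Schillewaert [DHMS] determined the outermost piece: for $n\geq 5$, an irreducible homomorphism $B_n\to B_m$ with non-cyclic image is an automorphism modulo the center.

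The inner pieces, however, are defined only on subgroups of $B_n$, whose index grows with $m$. In this paper we treat the irreducible homomorphisms on all finite index subgroups. The only property of these subgroups that we use is that they are fundamental groups of algebraic varieties.

*Three kinds of homomorphisms.* Let $\mathrm{Mod}_k$ be the mapping class group of a sphere with $k$ marked points. Let $P_k$ be its pure subgroup, $\mathcal T_k$ the Teichmüller space, and $M_{0,k}=\mathcal T_k/P_k$. For $m\ge3$, the group $B_m/Z(B_m)$ is the stabilizer of a marked point in $\mathrm{Mod}_{m+1}$. So a homomorphism $\rho:G\to B_m$ induces $\bar\rho:G\to\mathrm{Mod}_{m+1}$, and $\bar\rho$ determines $\rho$ up to multiplication by a homomorphism $G\to Z(B_m)\cong\mathbb Z$. A homomorphism is *irreducible* if its image preserves no multicurve.

Throughout, $X$ is a smooth connected complex quasi-projective variety, $\tilde X$ is its universal cover, and $G=\pi_1(X)$. A *pencil* is a surjective morphism from $X$ to a smooth curve with connected general fiber. Its *fiber group* $N\le G$ is the image of the fundamental group of a general fiber. The group $N$ is finitely generated and normal, and $G/N$ is the orbifold fundamental group of the curve [CKO]. We call $\rho:G\to\mathrm{Mod}_k$

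1. *elementary* if its image is virtually cyclic;
2. *fibered* if the fiber group of some pencil has finite image;
3. *algebraic* if there is a $\rho$-equivariant holomorphic or antiholomorphic map $\tilde X\to\mathcal T_k$ whose differential has complex rank at least two somewhere.

*Statement of the main theorem.*

**Theorem 1.1.** *Let $k\ge4$, and let $\rho:\pi_1(X)\to\mathrm{Mod}_k$ be irreducible and not elementary. Then $\rho$ is either fibered or algebraic, and not both. For fixed $X$ and $k$, only finitely many conjugacy classes of such $\rho$ are algebraic.*

Nothing is assumed about the kernel of $\rho$, the index of its image, or its monodromy at infinity.

*Cablings.* Let $\rho_0:G\to B_r$ be a homomorphism. Choose a strand $j$ in each $G$-orbit of strands, and let $G_j$ be its stabilizer. Choose coset representatives for $G/G_j$ and a homomorphism $\rho_j:G_j\to B_{m_j}$. In the braid $\rho_0(g)$, replace each strand of the orbit of $j$ by a cable of $m_j$ parallel strands. Into the cable running from $hj$ to $h'j$, where $h$ and $h'$ are coset representatives, insert $\rho_j(h'^{-1}gh)$. The result is a homomorphism $G\to B_m$ with $m=\sum[G:G_j]m_j$, which we call a *cabling*. The $\rho_j$ may themselves be cablings, and so on.

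The group $B_n$ is the fundamental group of the variety $\mathrm{Poly}_n$ of monic square-free polynomials of degree $n$. Its finite index subgroups correspond to finite covers of $\mathrm{Poly}_n$, so the three notions above apply to them.

**Theorem 1.2.** *Let $n,m\ge2$, and let $G$ be $B_n$ or any finite index subgroup of $B_n$. Every homomorphism $G\to B_m$ is conjugate to an iterated cabling of irreducible homomorphisms $\rho_j:G_j\to B_{m_j}$ with $[G:G_j]\le m$. For each piece with $m_j\geq3$, one of the following holds.*

1. *$\bar\rho_j$ has virtually cyclic image.*
2. *$\bar\rho_j$ is fibered, and factors through one of finitely many quotients of $G_j$, each of which is Fuchsian modulo a finite normal subgroup.*
3. *$\bar\rho_j$ is conjugate to one of finitely many algebraic homomorphisms.*

*The finite lists depend only on $G$ and $m$.*

*Pure braid groups.* The finite list in (3) is given by the solutions of $u+v=1$ in nowhere vanishing regular functions on finite covers of $\mathrm{Poly}_n$. We do not enumerate these in general. We do so for the pure braid groups $PB_n$, where $PB_n/Z(PB_n)=P_{n+1}$.

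**Corollary 1.3.** *Every homomorphism between pure braid groups is conjugate to an iterated cabling of irreducible homomorphisms between pure braid groups. If $n,m\ge3$ and $\rho:PB_n\to PB_m$ is irreducible, then one of the following holds.*

1. *$\bar\rho$ has cyclic image.*
2. *$\bar\rho$ factors through a forgetful map $PB_n\to P_{n+1}\to P_4\cong F_2$.*
3. *$4\le m\le n$, and $\bar\rho$ is a forgetful map $PB_n\to P_{n+1}\to P_{m+1}$ followed by conjugation by an element of the extended mapping class group.*

*Sharpness.* Pieces of type (2) cannot be avoided, even for $G=B_n$. Let $G_i\le B_n$ fix each of the first $i$ strands. Cable the identity of $B_n$ by the inclusion $G_1\to B_n$. Cable the latter, along its orbit of size $n-1$, by the inclusion $G_2\to B_n$. Along the orbit of size $n-2$, cable this by any composition $G_3\to PB_3\to F_2\to B_r$. Thus every pair of $r$-strand braids occurs inside a homomorphism $B_n\to B_m$ with $m\le rn^3$.

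New pieces of type (3) occur as well. For $n\ge4$, sending $(t_1,\dots,t_n)$ to $\{0,\pm\sqrt{t_i-t_1}\}$ induces an algebraic homomorphism $G_1\to B_{2n-1}$.

*Spaces of polynomials.* A homomorphism $\pi_1(X)\to B_m$ is the monodromy of a continuous family of square-free polynomials over $X$. Suppose the monodromy is irreducible, non-elementary, and not fibered. Theorem 1.1 says that, modulo affine changes of variable, the family or its complex conjugate can be deformed to an algebraic one. If $X$ is projective there are no nonconstant algebraic families, so every irreducible non-elementary homomorphism is fibered.

*Prior results.* Before [CKM] and [DHMS], homomorphisms $B_n\to B_m$ with $m\le n+1$ were studied by Artin, Lin, Dyer–Grossman, Bell–Margalit, and Castel; see [CKM] for the history. Huxford–Schillewaert [HS] treated $n,m\in\{3,4\}$. Chen–Salter [CSa] derived holomorphic rigidity from group-theoretic rigidity, while we argue in the opposite direction. Surjections from pure braid groups to free groups and to pure braid groups were determined in [CFR] and [Ch].

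Theorem 1.1 is modeled on the theorem of Corlette–Simpson [CSi] that a Zariski dense representation in $\mathrm{SL}_2(\mathbb C)$ either factors through a curve or is motivic. The closest work for mapping class groups is due to Daskalopoulos–Mese. They construct equivariant pluriharmonic maps to the completion of Teichmüller space, under a finite energy hypothesis in [DM1] and without it in [DM2]. Their holomorphicity theorem assumes that this map has real rank at least three. In genus zero, Theorem 1.1 gives a criterion in terms of $\rho$ alone, and its proof uses no harmonic maps.

Several ingredients have antecedents.

- Towers of genus zero covers were introduced by Anderson–Ihara [AI], who showed that they generate the maximal pro-$\ell$ cover. This corresponds to the injectivity in Proposition 3.1.
- Lemma 3.2(1) is close to the theorem of Wu–Ye [WY] that pure braid groups are RFRS.
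- The computations in Section 6 are akin to the description of Gaudin subalgebras in [AFV] and to the rigidity of Bol's web.
- Lemma 2.1, Proposition 4.1, and Lemma 5.2 are elementary counterparts of theorems of Scott–Swarup [SS], Gromov–Schoen [GS], and Ribes–Zalesskii [RZ].
- The analysis of cross ratios in Section 9 is due to Lin [Li].

*Idea of the proof.* We regard $\rho$ as a continuous family of points on the sphere. Hodge theory turns the linking numbers of these points into logarithmic one-forms on $X$. If $\rho$ is not fibered, the relations among these forms force them to come from algebraic functions. Linking numbers alone say little about a braid, so we repeat the argument in every genus zero $2$-cover. This shows that the continuous family and the algebraic one are conjugate in a pro-$2$ completion. Finally, a degeneration of the algebraic family supplies a multitwist, which forces the conjugating element to be discrete.

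## 2. Setup and overview

*Large subgroups.* A subgroup of $\mathrm{Mod}_k$ is *large* if it is irreducible and not virtually cyclic. We use the following facts from [Iv].

- A subgroup is large if and only if it contains two pseudo-Anosov elements with no common invariant foliation.
- Finite index subgroups and infinite normal subgroups of a large group are large.
- The centralizer of a large group is finite.

The group $P_k$ is torsion free. If $S$ is a sphere with set of punctures $A$, and $p\in S$, we have the Birman sequence
$$1\to F\to P_{A\cup p}\to P_A\to1,\qquad F=\pi_1(S,p).$$

**Lemma 2.1.** *Suppose that the image of $\Gamma\le P_{A\cup p}$ in $P_A$ contains a pseudo-Anosov element. If $\Gamma$ normalizes a nontrivial finitely generated subgroup $H\le F$ of infinite index, then $H$ is generated by a peripheral element and $\Gamma$ is reducible.*

*Proof.* Suppose $H$ is not generated by a peripheral element. Then the convex core of the corresponding cover of $S$ is a closed geodesic or has a nonempty finite set of boundary geodesics. The group $\Gamma$ permutes their conjugacy classes. This is impossible, since a pseudo-Anosov map has no periodic nonperipheral conjugacy class. So $H$ is generated by a peripheral element. In $P_{A\cup p}$ this element is a power of the Dehn twist about a curve enclosing $p$ and one puncture, and $\Gamma$ preserves that curve. ∎

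*Pencils.* Until the last step of the proof we pass to finite covers of $X$ freely. By Stein factorization, a pencil induces a pencil on the cover with group $G'$, with fiber group $N\cap G'$.

Suppose two pencils with fiber groups $N$ and $N'$ have different general fibers. Then a general fiber of the second dominates the base of the first, so
$$N'\text{ has finite index image in }G/N. \tag{2.1}$$
In particular, a homomorphism with infinite image kills the fiber group of at most one pencil.

*One-forms.* Let $\bar X$ be a smooth compactification with normal crossing boundary $D$. By [De],
$$H^1(X;\mathbb C)=H^0(\Omega^1_{\bar X}(\log D))\oplus\overline{H^0(\Omega^1_{\bar X})},$$
and logarithmic forms are closed. It follows that each $\alpha\in H^1(X;\mathbb R)$ is represented by $\frac1{2\pi}\mathrm{Im}\,\theta(\alpha)$ for a unique logarithmic form $\theta(\alpha)$ with real residues. The map $\theta$ is $\mathbb R$-linear and injective, and it commutes with pullback by morphisms.

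For a continuous map $u:X\to\mathbb C^*$, let $[u]$ be the pullback of the generator of $H^1(\mathbb C^*;\mathbb Z)$. If $u$ is a *unit*, that is, a nowhere vanishing regular function, then $\theta[u]=d\log u$. We write $\mathbb K$ for the function field of the cover in use, and $\Omega$ for the $\mathbb K$-vector space of rational one-forms.

**Lemma 2.2.** *Let $h$ be a homomorphism from $G$ to a free group $\Phi$.*

1. *If $h(G)$ is nonabelian, then $h$ kills a fiber group.*
2. *We have $\theta(h^*\alpha)\wedge\theta(h^*\beta)=0$ for all $\alpha,\beta\in H^1(\Phi;\mathbb R)$.*

*Proof.* We may assume $h$ is surjective. If $\Phi$ is abelian, the two classes are linearly dependent and (2) holds. Suppose $\Phi$ is nonabelian. The characters of $\Phi$ form a positive-dimensional torus of characters $\chi$ with $H^1(G;\mathbb C_\chi)\neq0$. By Arapura's theorem [Ar], every such torus containing the trivial character is pulled back by a pencil. If $N$ is its fiber group, then $h(N)$ is a finitely generated normal subgroup of $\Phi$ contained in $[\Phi,\Phi]$, hence trivial. So $h^*\alpha$ and $h^*\beta$ are pulled back from the base curve, and so are their forms. ∎

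*Configurations.* A *configuration* is a finite set $J$ of continuous maps $\tilde X\to\mathbb P^1$ that are distinct at every point, are invariant under a finite index subgroup of $G$, and include the constants $0,1,\infty$. It has a monodromy $\rho_J$ with values in $P_J$. Since $M_{0,J}$ is aspherical, homotopy classes of configurations correspond to conjugacy classes of homomorphisms. We call $J$ large or reducible if the image of $\rho_J$ is.

We call $J$ *algebraic* if its finite elements are regular functions on a finite cover. Its *rank* is then the dimension of its image in $M_{0,J}$.

The *linking classes* of $J$ are the classes $[x-y]$ for distinct finite $x,y\in J$. Applying Lemma 2.2(2) to the map $(x-z)/(y-z)$ into $\mathbb C\setminus\{0,1\}$ shows that
$$\theta[x-y],\ \theta[y-z],\ \theta[x-z]\ \text{ lie on an affine line in }\Omega. \tag{2.2}$$

To *renormalize* $J$ is to apply, pointwise, the Möbius transformation taking a chosen triple in $J$ to $0,1,\infty$. To *double* $J$ is to replace it by $\sqrt J=\{y:y^2\in J\}$. A *descendant* of $J$ is the result of finitely many such operations. Pseudo-Anosov maps lift to pseudo-Anosov maps, so descendants of a large configuration are large. If $g$ has trivial monodromy for a descendant, then it has trivial monodromy for $J$.

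*Outline.* Sections 3–5 contain the group-theoretic tools. Section 6 makes five points algebraic, which is the base case. Section 7 makes one more point algebraic, which is the inductive step. We prove Theorem 1.1 in Section 8, and its consequences in Section 9.

## 3. Planar covers

Let $S$ be a sphere with at least three punctures, $F=\pi_1(S)$, and $\hat F$ the pro-$2$ completion of $F$. The words open and closed refer to the pro-$2$ topology, and a bar denotes closure in $\hat F$. Recall that $F$ embeds in $\hat F$.

An open subgroup $U\le F$ is *planar* if the corresponding cover $S_U$ has genus zero. Any inclusion of planar subgroups refines to a chain of index two inclusions, each given by a double cover branched at two punctures. In this section we show that planar covers determine $\hat F$.

**Proposition 3.1.** *The natural map $\hat F\to\varprojlim U\backslash F$, with the limit taken over all planar $U$, is a bijection.*

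*Proof.* Take disjoint arcs joining one puncture to each of the others, and let $x_1,\dots,x_r$ be the dual basis of $F$. Put $\xi_i=x_i-1$. Then $\Lambda=\mathbb F_2[[\hat F]]$ is the ring of noncommutative power series in the $\xi_i$. The coefficient functions $\mu_v$, indexed by monomials $v$, span the space $\mathcal C$ of continuous functions $\hat F\to\mathbb F_2$, and $\Lambda$ is dual to $\mathcal C$.

For planar $U$, let $\Sigma_U$ be the Schreier graph of $U\backslash F$. An $\mathbb F_2$-valued $1$-cochain $\eta$ on $\Sigma_U$ has a *primitive* $\hat\eta:F\to\mathbb F_2$, obtained by evaluating $\eta$ on paths from the base vertex. The class of $\eta$ in $H^1(U;\mathbb F_2)$ is recorded by the even set of punctures of $S_U$ about which its period is nonzero. If this set has at most two elements, then $\hat\eta$ factors through $U'\backslash F$ for a planar $U'\le U$. This applies to the indicator of a single edge, since an edge is dual to an arc joining two punctures.

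*Step 1: for each planar $U_0$, the space $\mathcal C$ is spanned by functions that factor through $U\backslash F$ with $U\le U_0$ planar.* We show by induction on the length of $v$ that $\mu_v$ lies in this span. Suppose $\mu_v$ is a sum of indicator functions of cosets $Uw$ of such subgroups. Then $\mu_{v\xi_i}$ is the sum of the primitives of the edges from $Uw$ to $Uwx_i$. Indeed, both functions vanish at $1$, and both change by $\delta_{ij}\mu_v(g)$ when $g$ is replaced by $gx_j$. This proves Step 1, and with it injectivity.

*Step 2: the map $\Lambda\to\mathcal M=\varprojlim\mathbb F_2[U\backslash F]$ is surjective.* Let $\mathbf m=(\mathbf m_U)\in\mathcal M$, with augmentation $e(\mathbf m)$. If the class of a cochain $\eta$ on $\Sigma_U$ has at most two elements, define $c_U(\eta)$ by evaluating $\hat\eta$ on $\mathbf m$.

This is additive on the cochains whose classes lie in a given triple of punctures, because the $(\mathbb Z/2)^2$-cover branched over three points is planar. Fix a puncture $b$. The cochains are spanned by the coboundaries together with one cochain of class $\{a,b\}$ for each $a\neq b$. Extend $c_U$ linearly from these. By additivity on the triples $\{a,a',b\}$, the extension agrees with the original definition wherever that applies. Thus $c_U$ is a $1$-chain. Evaluating on coboundaries gives $\partial c_U=\mathbf m_U-e(\mathbf m)\cdot U$.

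Let $U'\le U$ be planar of index two, and take $b$ to be one of the branch points. A cochain whose class is contained in $\{a,b\}$ pulls back to a cochain whose class has at most two elements, and the primitive is unchanged. Hence $c_{U'}$ projects to $c_U$.

Sorting edges by their labels, we obtain $\mathbf m=e(\mathbf m)+\sum\mathbf m_i\xi_i$ with $\mathbf m_i\in\mathcal M$. Now iterate. Long monomials annihilate each $\mathbb F_2[U\backslash F]$, since $F$ acts through a finite $2$-group. So $\mathbf m$ is the image of a power series.

*Step 3.* Let $(t_U)$ be a compatible system of cosets. Step 2 gives a functional $\lambda$ on $\mathcal C$ with $\lambda(f)=f(t_U)$ whenever $f$ factors through $U\backslash F$. Let $f$ factor through $U_0\backslash F$, and let $f'\in\mathcal C$. Expanding $f'$ by Step 1 gives $\lambda(ff')=\lambda(f)\lambda(f')$. Such $f$ span $\mathcal C$, so $\lambda$ is a ring homomorphism. It is therefore evaluation at a point of $\hat F$. ∎

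One consequence is the following.
$$\text{Each }c\ne1\text{ in }F\text{ lies in a planar }U\text{ and is nonzero in }H_1(U;\mathbb Z). \tag{3.1}$$
Indeed, choose a planar subgroup not containing $c$, join it to $F$ by index two inclusions, and take the last term containing $c$.

Now let $A\cup\{p\}$ be a configuration, and let $F$ be the kernel of $P_{A\cup p}\to P_A$. A planar $U\le F$ prescribes a sequence of renormalizations and doublings. These produce a descendant $A_U$ of $A$ and a lift $p_U$ of $p$. If $g\in G$ has monodromy $c\in U$, then the monodromy of $A_U$ along $g$ is trivial, and $[p_U-a](g)$ is the winding number of $c$ about $a\in A_U$.

**Lemma 3.2.** *Let $J$ be a configuration.*

1. *We have $\rho_J(g)=1$ if and only if each linking class of each descendant of $J$ vanishes on a positive power of $g$.*
2. *If $J$ is large, then some descendant contains an element $x$ such that $\{0,1,\infty,x\}$ has nonabelian monodromy.*

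*Proof.* In (1) the forward implication is clear. If $\rho_J(g)\neq1$, take a minimal subconfiguration $A\cup\{p\}$ on which $g$ has nontrivial monodromy. This monodromy lies in $F$, and (3.1) gives a nonzero linking number.

For (2), take a minimal subconfiguration $A\cup\{p\}$ with non-solvable monodromy group. That group meets $F$ in a nonabelian subgroup $E$. Apply (3.1) to some $c_1\neq1$ in $E$ to obtain $U_1$. Then apply (3.1), inside $U_1$, to a nontrivial commutator $c_2$ of elements of $E\cap U_1$, to obtain $U=U_2$.

Since $c_2$ vanishes in $H_1(U_1)$, a power of $c_1$ and $c_2$ are independent in $H_1(U)$. So there are finite $a,b\in A_U$ whose winding numbers are independent on these two elements. We take $x=(p_U-a)/(b-a)$. ∎

## 4. Reducible subconfigurations

Here we show that a homomorphism which becomes reducible after forgetting one point is fibered.

**Proposition 4.1.** *If $A\cup\{p\}$ is large and $A$ is reducible, then $\rho_{A\cup p}$ kills a fiber group on a finite cover of $X$.*

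We first set up a construction that is also used in Section 5. Let $\Gamma$ be a group containing $F$ as a normal subgroup. Suppose $\Gamma$ acts without inversions on a tree $T$, with $F\backslash T$ finite and with closed edge stabilizers in $F$. For an open characteristic subgroup $U\le F$, let $\Theta_U=U\backslash T$, and let $\Gamma_U$ be the kernel of the action of $\Gamma$ on this finite graph.

Fix a vertex $v$. Sending $h$ to the image of the path $[v,hv]$ defines a homomorphism
$$\pi_U:\Gamma_U\to\pi_1(\Theta_U)$$
to a free group. It kills elliptic elements. For $U'\le U$, its restriction to $\Gamma_{U'}$ factors through $\pi_{U'}$.

**Lemma 4.2.** *Let $h\in\Gamma$ be hyperbolic. For all sufficiently small $U$, we have $\pi_U(h^n)\neq1$ whenever $n\neq0$ and $h^n\in\Gamma_U$.*

*Proof.* Modulo $\langle h\rangle$, the axis of $h$ has finitely many pairs of consecutive edges. Orient each pair away from its common vertex. Since edge stabilizers are closed, no pair is identified in $\Theta_U$ once $U$ is small. As $U$ is normal in $\Gamma$, the whole axis is then immersed in $\Theta_U$. ∎

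*Proof of Proposition 4.1.* The image of $\rho_A$ is pure and reducible, so it fixes a curve. Let $\Gamma\le P_{A\cup p}$ be the preimage of the stabilizer of this curve, and let $T$ be the tree dual to its lifts. Edge stabilizers in $F$ are centralizers, so they are closed. A vertex stabilizer in $F$ is an infinite reducible subgroup of $P_{A\cup p}$, so no pseudo-Anosov element normalizes it. Hence the pseudo-Anosov elements of $\Gamma$ are hyperbolic on $T$.

Let $H$ be the image of $\rho_{A\cup p}$. We claim that $\pi_U(H\cap\Gamma_U)$ is nonabelian for all small $U$. Choose a pseudo-Anosov $h\in H$, and choose $U$ as in Lemma 4.2. If the image is abelian, then the kernel is an infinite normal subgroup of a large group, so it contains a pseudo-Anosov $h'$. For small $U'\le U$, suitable powers of $h$ and $h'$ have nontrivial images under $\pi_{U'}$. These images have no common power, since $\pi_U$ kills only the second. So they do not commute, which proves the claim.

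By Lemma 2.2, for each small $U$ the map $\pi_U\circ\rho_{A\cup p}$ kills a fiber group on a finite cover. By (2.1), these all come from one pencil. Let $N$ be its fiber group. If $\rho_{A\cup p}(N)$ were nontrivial, it would contain a pseudo-Anosov element, contradicting Lemma 4.2. ∎

## 5. From pro-2 conjugacy to conjugacy

We keep the notation of the Birman sequence, and work in the associated extension of $P_A$ by $\hat F$. This section is devoted to the following criterion.

**Proposition 5.1.** *Let $\sigma_1,\sigma_2:G\to P_{A\cup p}$ induce the same homomorphism to $P_A$, and suppose the latter has large image. Assume that:*

- *(a) $\sigma_1=t\sigma_2t^{-1}$ for some $t\in\hat F$;*
- *(b) some $\sigma_2(\gamma)$ is a multitwist with nontrivial image in $P_A$, whose exponents are all positive, except possibly on a curve enclosing $p$ and a single puncture;*
- *(c) $\sigma_1$ is irreducible.*

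*Then $t\in F$.*

We need two lemmas.

**Lemma 5.2.** *If $H$ and $H'$ are free factors of $F$, then $F\bar H\cap F\bar H'=F\,\overline{H\cap H'}$.*

*Proof.* Let $K\le F$ be finitely generated and closed, and let $x\in F$. We claim that if $\bar H$ meets $\bar Kx$, then $H$ meets $Kx$.

Extend a basis of $H$ to a basis of $F$. In the Schreier graph of $K$, choose a finite connected subgraph $\Delta$ that carries the fundamental group and contains the vertices $K$ and $Kx$. Since $K$ is closed, $\Delta$ embeds in the Schreier graph of some open $U\ge K$. The mod $2$ chain traced in this finite graph by $w\in F$ is a continuous function of $w$. So an element of $\bar H\cap\bar Kx$ gives a chain that lies in $\Delta$, uses only letters of $H$, and has boundary $Kx-K$. Hence a path in $\Delta$ with letters in $H$ joins $K$ to $Kx$. This proves the claim, and by inversion the claim also holds for left cosets.

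Now let $t\in F\bar H\cap F\bar H'$. After multiplying on the left by an element of $F$, we have $t\in\bar H\cap x\bar H'$ with $x\in F$. Free factors are closed, since they are retracts. For an open normal $U$, apply the claim to the coset of $H'\cap U$ in $xH'$ whose closure contains $t$. We obtain an element of $H\cap xH'$ congruent to $t$ modulo $\bar U$. So $t$ lies in the closure of $H\cap xH'$, which is a coset of $H\cap H'$. The reverse inclusion is clear. ∎

**Lemma 5.3.** *Under hypotheses (a) and (b), we have $t\in F\bar L$ for a proper free factor $L$.*

*Proof.* Write $\varphi=\sigma_2(\gamma)$ and $\psi=\sigma_1(\gamma)$. Consider the disks that miss $p$ and are bounded by a twisting curve of $\varphi$ that is essential in $S$. Let $D$ be an innermost one. Its interior contains no twisting curve. Choose an arc $\alpha\subset D$ joining two punctures $a_1$ and $a_2$.

Let $T$ be the tree dual to the lifts of $\alpha$. The group $\Gamma=\langle F,\varphi\rangle$ acts on $T$, and $F$ acts simply transitively on the edges. The element $\varphi$ fixes the base vertex $v$. The stabilizer of $v$ in $F$ is the proper free factor $L=\pi_1(S\setminus\alpha,p)$. We prove two claims.

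*Claim 1: $\psi$ fixes a vertex of $T$.* Suppose not. Choose $U$ as in Lemma 4.2, and $n\geq1$ with $\varphi^n,\psi^n\in\Gamma_U$. For $x\in F$, the element $\psi^nx\varphi^{-n}x^{-1}$ lies in $F$ and tends to $1$ as $x\to t$. Its image under $\pi_U$ is $\pi_U(\psi^n)$, because $\varphi$ is elliptic. But $\pi_U|_U$ is continuous for the pro-$2$ topologies, and free groups are residually finite $2$-groups. So $\pi_U(\psi^n)=1$, a contradiction.

*Claim 2: $v$ is the only fixed point of $\varphi$ in $\hat F/\bar L$.* Let $\delta$ be a path from $p$ to $\alpha$, determining an edge $\epsilon$. Then $\varphi\epsilon=w\epsilon$, where $w=\varphi(\delta)\delta^{-1}$.

There are at least two punctures outside $D$. Let $b$ be one that is not enclosed with $p$ by the exceptional curve in (b). Up to sign, the intersection number of $w$ with an arc from $a_1$ to $b$ is the sum of the exponents of the twisting curves that separate $D$ from both $p$ and $b$. This sum includes $\partial D$ and omits the exceptional curve, so it is positive. Thus $[w]\neq0$ in $H_1(F;\mathbb Z)$.

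Since $\varphi$ acts trivially on $H_1(F)$, we have $\varphi^n(y\epsilon)=y'\epsilon$ with $[y']=[y]+n[w]$. So for each $n\ge1$, the element $\varphi^n$ fixes no edge of $\Theta_{U'}$ once $U'$ is small. Also, $\varphi$ acts on each $\Theta_U$ with order a power of $2$, because an automorphism of a finite $2$-group that is trivial on the abelianization has $2$-power order.

For $s\in F$, let $c_U(sv)$ be the mod $2$ chain in $\Theta_U$ given by the image of $[v,sv]$. It is unchanged if $s$ is multiplied on the left by the square of an element of $U$. So $c_U$ extends to a continuous $\varphi$-equivariant function on $\hat F/\bar L$.

Let $v'\in\hat F/\bar L$ be fixed by $\varphi$. Given $U$, choose $n$ so that $\varphi^n$ acts trivially on $\Theta_U$. Then choose $U'\le U$ so that $\varphi^n$ fixes no edge of $\Theta_{U'}$. The chain $c_{U'}(v')$ is a sum of $\varphi^n$-orbits. Each orbit has even size and lies over a single edge of $\Theta_U$. Hence $c_U(v')=0$. Taking boundaries gives $v'=v$ in $\Theta_U$. Since $U$ is arbitrary, Claim 2 follows.

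By Claim 1, $\psi$ fixes $xv$ for some $x\in F$. Then $\varphi$ fixes $t^{-1}xv$, so $t\in x\bar L$ by Claim 2. ∎

*Proof of Proposition 5.1.* Let $H$ be a free factor of least rank with $t\in F\bar H$. It is proper by Lemma 5.3. By (a), we have $\sigma_2(g)t\sigma_2(g)^{-1}\in Ft$. So $t\in F\bar H'$ for $H'=\sigma_2(g)H\sigma_2(g)^{-1}$. The intersection $H\cap H'$ is a free factor of both $H$ and $H'$. Lemma 5.2 and minimality give $H'=H$. Thus $\sigma_2(G)$ normalizes $H$.

Suppose $H\neq1$. By Lemma 2.1 it is cyclic. Write $t\in x\bar H$ with $x\in F$. Then $\sigma_1(G)$ normalizes $tHt^{-1}=xHx^{-1}$, so it is reducible by Lemma 2.1. This contradicts (c). Hence $H=1$. ∎

## 6. Five points

The base case of our induction is as follows.

**Proposition 6.1.** *Let $J=\{0,1,\infty,x,y\}$ be a configuration whose monodromy group has finite index in $P_5$, and suppose $\theta[x]\wedge\theta[y]\neq0$. Then $J$ or its complex conjugate is homotopic to an algebraic configuration of rank two.*

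A *model* for a configuration $J$ consists of an algebraic configuration $Z$, a bijection $x\mapsto z_x$ from $J$ to $Z$ fixing $0,1,\infty$, and a real constant $\kappa\neq0$, such that
$$[x-y]=\kappa[z_x-z_y]\quad\text{for all distinct finite }x,y\in J.$$
Models are preserved by renormalization, since the new differences are monomials in the old ones.

If some linking class is nonzero, there is at most one model. Indeed, if $[x]\ne0$, then $\theta[1-x]=\frac{z_x}{z_x-1}\,\theta[x]$, which determines $z_x$ and then $\kappa$. If $[x]=0$, choose $x'$ with $[x']\neq0$, and determine $z_{x'}/z_x$ in the same way.

**Lemma 6.2.** *If $\theta[x]\wedge\theta[y]\ne0$ and the classes $[x],[1-x],[y],[1-y],[x-y]$ are linearly independent, then $\{0,1,\infty,x,y\}$ has a model of rank two.*

*Proof.* By (2.2), the form $\theta[1-x]$ is a $\mathbb K$-multiple of $\theta[x]$, and the ratio is not $0$ or $1$. The same holds for $y$. So there are $u,v\in\mathbb K\setminus\{0,1\}$ and $\mathbb K$-independent $\mu,\nu\in\Omega$ with
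$$\theta[x]=\frac\mu u,\quad\theta[1-x]=\frac\mu{u-1},\quad\theta[y]=\frac\nu v,\quad\theta[1-y]=\frac\nu{v-1}.$$
By (2.2) again, $\theta[x-y]$ lies on the line through $\mu/u$ and $\nu/v$, and on the line through $\mu/(u-1)$ and $\nu/(v-1)$. Solving gives $u\ne v$ and $\theta[x-y]=(\mu-\nu)/(u-v)$.

Since the first two forms are closed, $d\mu=0$ and $du\wedge\mu=0$. Likewise $d\nu=0$ and $dv\wedge\nu=0$. Write $du=c\mu$ and $dv=c'\nu$. Since the fifth form is closed, $(du-dv)\wedge(\mu-\nu)=0$, so $c=c'$. Then $dc\wedge\mu=dc\wedge\nu=0$, so $c$ is constant.

If $c=0$, then $u$ and $v$ are constant. Five $\mathbb R$-independent forms would then lie in $\mathbb C\mu+\mathbb C\nu$, which is impossible. So the five forms are $c^{-1}$ times the logarithmic derivatives of $u,1-u,v,1-v,u-v$. The forms are regular, so these functions are units. The residues are real, so $\kappa=c^{-1}$ is real. ∎

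**Lemma 6.3.** *Let $Z$ be an algebraic configuration of rank at least two. Suppose we are given a closed regular one-form $\theta_b$ for each finite $b\in Z$, such that $\theta_a$, $\theta_b$, $d\log(a-b)$ are collinear for all $a\ne b$. Then there is a unique $z\in\mathbb P^1(\mathbb K)$ for which one of the following holds.*

1. *$z\notin Z$, the set $Z\cup\{z\}$ is an algebraic configuration, and $\theta_b=d\log(z-b)$ for all $b$.*
2. *$z$ is a finite element of $Z$, and $\theta_b=d\log(z-b)$ for all $b\ne z$.*
3. *$z=\infty$, and all the $\theta_b$ are equal.*

*Proof.* In $\mathbb K\oplus\Omega$, let $\ell_b$ be the line through $(b,db)$ with direction $(1,\theta_b)$. The hypothesis says that any two of these lines are coplanar, so they meet in the projective closure. Choose $u,v\in Z$ with $du\wedge dv\neq0$. The points $(b,db)$ for $b=0,1,u,v$ are not coplanar, so the lines do not all lie in one plane. Pairwise incident lines that do not lie in one plane have a unique common point.

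If this point is at infinity, we have (3). If it is $(a,da)$ with $a\in Z$, we have (2). Otherwise it is $(z,dz+\eta)$ with $z\notin Z$, and
$$\theta_b=d\log(z-b)+\frac{\eta}{z-b}.$$
Closedness gives $(z-b)\,d\eta=(dz-db)\wedge\eta$ for all $b$. Comparing $b=0$ and $b=1$ gives $d\eta=0$. Comparing $b=0$ with $b=u,v$ gives $du\wedge\eta=dv\wedge\eta=0$, so $\eta=0$. Each $z-b$ is a unit because $\theta_b$ is regular. This is (1). Each alternative exhibits the common point of the lines, which gives uniqueness. ∎

Suppose $Z\cup\{p\}$ is a configuration, with $Z$ as in the lemma. By (2.2), the lemma applies to $\theta_b=\theta[p-b]$. We call $z$ the *shadow* of $p$.

Equivalently, $z$ either belongs to $Z$ or extends it to an algebraic configuration, and $[f(p)]=[f(z)]$ for every product $f(y)$ of a unit and integer powers of the $y-b$ that has no zero or pole at $z$. This description shows that shadows commute with renormalization. It also shows that if $z'$ is the shadow of $\sqrt p$ with respect to $\sqrt Z$, then $z'^2$ is the shadow of $p$.

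*Proof of Proposition 6.1.* The configuration $J$ is pulled back from the tautological algebraic configuration $J_0$ over $M_{0,5}$, by a map with finite index image on $\pi_1$. So each descendant of $J$ is pulled back from a descendant of $J_0$, and the two satisfy the same linear relations among their linking classes. In particular Lemma 6.2 applies to $J$, and gives a model $Z$ with constant $\kappa$.

*Claim: every descendant of $J$ is modeled by the corresponding descendant of $Z$, with constant $\kappa$.* It suffices to treat the doubling of a descendant $J'$ with model $Z'$.

Choose $x_1,x_2\in J'$ whose partners in $Z'$ are algebraically independent, and let $y_i=\sqrt{x_i}$. Then $\theta[y_1]\wedge\theta[y_2]\ne0$. The corresponding functions in the descendant of $J_0$ are algebraically independent. Otherwise $[y_1]$ and $[y_2]$ would factor through the free fundamental group of an affine curve, contrary to Lemma 2.2(2). So these functions define a dominant map to $M_{0,5}$, and the five linking classes of $\{0,1,\infty,y_1,y_2\}$ are independent. Lemma 6.2 gives a model of this subconfiguration, with some constant $\kappa'$.

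Add the remaining points $p$ of $\sqrt{J'}$ one at a time, applying Lemma 6.3 to the forms $\theta[p-b]/\kappa'$. Alternatives (2) and (3) are linear relations among linking classes. They fail in the descendant of $J_0$, where each point is its own shadow. So (1) always holds, and we obtain a model $y\mapsto w_y$ of $\sqrt{J'}$.

The function $w_{-1}$ is constant, and $y\mapsto w_{-y}/w_{-1}$ is another model. By uniqueness $w_{-y}=w_{-1}w_y$. So $w_{-1}^2=1$, and hence $w_{-1}=-1$. It follows that $y^2\mapsto w_y^2$ is a model of $J'$ with constant $\kappa'$. By uniqueness it equals $Z'$, and $\kappa'=\kappa$. This proves the claim.

By the claim and Lemma 3.2(1), the maps $\rho_J$ and $\rho_Z$ have the same kernel. Both have finite index image in $P_5$, the latter because $Z$ has rank two. Korkmaz [Ko] proved that every isomorphism between finite index subgroups of $\mathrm{Mod}_5$ is conjugation by an element of the extended mapping class group. Such an element acts on $M_{0,5}$ by permuting the marked points, possibly followed by complex conjugation. The proposition follows. ∎

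## 7. Adding a point

We now combine Propositions 3.1 and 5.1 to obtain the inductive step.

**Proposition 7.1.** *Let $A$ be a large algebraic configuration of rank at least two, and let $A\cup\{p\}$ be a large configuration. Then $p$ is homotopic, in the complement of $A$, to a regular function.*

*Proof.* Pass to a finite cover so that all the points are functions on $X$. Let $Y\subset X\times\mathbb P^1$ be the complement of the graphs of $A$, and let $\tilde Y$ be its universal cover. The group $\Pi=\pi_1(Y)$ is an extension of $G$ by $F$. It maps to $P_{A\cup p}$, by a map that is the identity on $F$.

Choose a lift $\tilde p:\tilde X\to\tilde Y$ of $p$. Its stabilizer defines a section $\sigma_1:G\to\Pi$. For planar $U$, the quotient $U\backslash\tilde Y$ is the complement of $A_U$ in $\tilde X\times\mathbb P^1$, and $\tilde p$ projects to $p_U$.

Let $z$ be the shadow of $p$. We define a $\Pi$-set $\mathcal S=F/I$ and a second section $\sigma_2$ that fixes its base point.

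- *Case 1: $z\notin A$.* Let $\mathcal S$ be the set of lifts of $z$ to $\tilde Y$. Then $I=1$, and $\sigma_2$ is the section given by $z$.
- *Case 2: $z=a\in A$.* Let $\mathcal S$ be the set of cusps of $\tilde Y$ over $a$. Then $I=\langle\tau\rangle$ is peripheral. Let $\sigma_2$ be given by a small push-off of $a$, so that $\sigma_2(G)$ centralizes $\tau$.

In both cases, $U\backslash\mathcal S$ is the set of points over $z$ in the cover given by $U$. Each $A_U$ is algebraic of rank at least two, so $p_U$ has a shadow $z_U$. As noted after Lemma 6.3, the $z_U$ form a compatible system of elements of the sets $U\backslash\mathcal S$.

Let $g\in G$ and $U'=\sigma_1(g)U\sigma_1(g)^{-1}$. The element $\sigma_1(g)$ induces a holomorphic isomorphism $U\backslash\tilde Y\to U'\backslash\tilde Y$ that covers $g$ and takes $p_U$ to $p_{U'}$. By uniqueness of shadows, it takes $z_U$ to $z_{U'}$.

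*Claim: $\sigma_1(G)$ fixes a point of $\hat F/\bar I$.* In Case 1, Proposition 3.1 turns the system $(z_U)$ into a point of $\hat F$, and we have just shown that it is fixed.

In Case 2, let $U_j$ correspond to the cyclic cover of degree $2^j$ that is totally ramified at $a$ and at one other puncture. Let $R_j$ be the normal closure of $\tau^{2^j}$ in $F$. Then $U_j/R_j$ is the fundamental group of this cover with the puncture over $a$ filled in. It acts simply transitively on $R_j\backslash\mathcal S$. Its planar subgroups correspond to planar subgroups of $F$.

Applying Proposition 3.1 to $U_j/R_j$, we obtain a fixed point in the completion of $R_j\backslash\mathcal S$. Every open characteristic $V\le F$ contains some $R_j$. So each finite set $V\backslash\mathcal S$ has a fixed point, and the claim follows by compactness.

Let $t\bar I$ be a fixed point. In Case 1 this says that $\sigma_1=t\sigma_2t^{-1}$. In Case 2 it says that
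$$\sigma_1(g)=t\,\tau^{\lambda(g)}\sigma_2(g)\,t^{-1}$$
for some homomorphism $\lambda:G\to\mathbb Z_2$. The group $\Pi$ acts trivially on $H_1(F)$, so the class of $\sigma_1(g)\sigma_2(g)^{-1}\in F$ is $\lambda(g)[\tau]$. Since $[\tau]$ is primitive, $\lambda(g)\in\mathbb Z$. We replace $\sigma_2$ by $\tau^\lambda\sigma_2$. Hypothesis (a) of Proposition 5.1 now holds in both cases.

Some element of $A$ is a nonconstant unit, so it has a zero or pole along a boundary divisor of $\bar X$. Let $\gamma$ be a small loop about a general point of this divisor. The monodromy of any algebraic configuration along $\gamma$ is a product of positive twists about the curves pinched in its stable limit. For $A$ this product is nontrivial.

In Case 1, applying this to $A\cup\{z\}$ gives hypothesis (b). In Case 2, the element $\sigma_2(\gamma)$ is the multitwist for $A$, with $p$ placed beside $a$, times a power of the twist about the curve enclosing $p$ and $a$. So (b) holds here too. Hypothesis (c) holds by assumption.

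Proposition 5.1 now gives $t\in F$. In Case 2, the group $\sigma_1(G)$ would centralize a conjugate of $\tau$ and so be reducible. Hence we are in Case 1. The sections $p$ and $z$ are conjugate by an element of $F$, and the fibers of $Y$ are aspherical. So they are homotopic. ∎

## 8. Proof of the main theorem

We begin with a uniqueness statement.

**Lemma 8.1.** *If $\rho:G\to\mathrm{Mod}_k$ has large image, there is at most one $\rho$-equivariant holomorphic map $\tilde X\to\mathcal T_k$.*

*Proof.* We may assume the image is pure. By the big Picard theorem, holomorphic maps $X\to\mathbb C\setminus\{0,1\}$ are algebraic. So two equivariant maps give nonconstant algebraic configurations with the same linking classes. These agree by uniqueness of models. The two maps to $\mathcal T_k$ then differ by an element of $P_k$ that centralizes $\rho(G)$, and such an element is trivial. ∎

*Proof of Theorem 1.1.* On a finite cover, $\rho$ is the monodromy of a large configuration. By Lemma 3.2(2), this has a large descendant $J$ containing some $Q=\{0,1,\infty,x\}$ with nonabelian monodromy. By Lemma 2.2, $\rho_Q$ kills a fiber group $N$. We consider two cases.

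*Case 1: $\rho_J(N)=1$.* Then $\rho$ kills the fiber group of a pencil on some finite Galois cover of $X$. It also kills the fiber groups of the Galois translates of this pencil. By (2.1), the translates all coincide. So the pencil descends to $X$, where its fiber group has finite image. Thus $\rho$ is fibered.

*Case 2: $\rho_J(N)\ne1$.* We proceed in three steps.

*Step 1: finding five points.* Build $J$ from $Q$ by adding one point at a time. Every term of this chain is large or reducible, and $Q$ and $J$ are large. Let $A\cup\{y\}$ be the first large term whose monodromy does not kill $N$.

If $A$ were reducible, Proposition 4.1 would give a fiber group killed by $\rho_{A\cup y}$, and hence by $\rho_Q$. By (2.1) it would have finite index in $N$. This is impossible, since $P_{A\cup y}$ is torsion free. So $A$ is large and $\rho_A(N)=1$.

By Lemma 2.1, $\rho_{A\cup y}(N)$ has finite index in the kernel of $P_{A\cup y}\to P_A$. Forgetting points, we see that $\rho_{Q\cup y}(N)$ has finite index in the kernel of $P_{Q\cup y}\to P_Q$. It also follows that the image of $N$ has finite index in $P_{Q'}$, where $Q'=\{0,1,\infty,y\}$.

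Let $N'$ be the fiber group killed by $\rho_{Q'}$. Its pencil differs from that of $N$, so $\rho_Q(N')$ is nonabelian by (2.1). Thus $\rho_{Q\cup y}(N')$ is a nonabelian, finitely generated subgroup of the kernel of $P_{Q\cup y}\to P_{Q'}$. By Lemma 2.1 it has finite index there. So $\rho_{Q\cup y}$ has finite index image in $P_5$.

The forms $\theta[x]$ and $\theta[y]$ are nonzero and are pulled back by different pencils. Hence $\theta[x]\wedge\theta[y]\ne0$.

*Step 2: making $J$ algebraic.* Now build $J$ from $Q\cup\{y\}$ one point at a time. Every term is large. Otherwise some step would lead from a reducible term to a large one, and Proposition 4.1 would give a fiber group killed by both $\rho_Q$ and $\rho_{Q'}$.

After complex conjugation if necessary, Proposition 6.1 makes $Q\cup\{y\}$ algebraic of rank two. Proposition 7.1 then makes the remaining points algebraic, one at a time. Each homotopy extends to all of $J$, because forgetful maps are fiber bundles.

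*Step 3: descent.* Suppose a doubling $\sqrt{J'}$ has an equivariant holomorphic map to Teichmüller space. The involution $y\mapsto-y$ commutes with the monodromy of $\sqrt{J'}$. By Lemma 8.1, the map takes values in the fixed locus of this involution, which is the Teichmüller space of $J'$. So $J'$ has such a map, of the same rank.

Repeating this, we obtain a holomorphic map $\Psi:\tilde X\to\mathcal T_k$ that is equivariant for a finite index normal subgroup of $G$. For $g\in G$, the map $\rho(g)^{-1}\circ\Psi\circ g$ has the same property, so it equals $\Psi$ by Lemma 8.1. Thus $\rho$ is algebraic.

*The remaining assertions.* If $\rho$ is fibered, then on a finite cover all linking classes are pulled back from one curve. The wedge of any two of their forms is then zero, so $\rho$ is not algebraic.

For finiteness, there are finitely many homomorphisms from $G$ to the symmetric group on $k$ letters. Fix one, with kernel $G'$ and corresponding cover $X'$. By the de Franchis theorem, there are finitely many nonconstant morphisms $X'\to\mathbb C\setminus\{0,1\}$. A nonconstant algebraic configuration is determined by its nonconstant elements and their ratios with its constant ones, which are such morphisms. So there are finitely many possibilities for $\rho|_{G'}$ up to conjugacy. This restriction determines each $\rho(g)$ up to the finite centralizer of $\rho(G')$, and $G$ is finitely generated. ∎

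## 9. Proofs of Theorem 1.2 and Corollary 1.3

*Proof of Theorem 1.2.* We use the interior/exterior decomposition of [CKM, Section 3], allowing cables of different sizes. Let $\rho:G\to B_m$. Consider the invariant un-nested multicurves, including the empty one. Collapsing the disks that such a multicurve bounds leaves $r\ge2$ marked points. Choose the multicurve so that $r$ is least.

Collapsing gives a homomorphism $\rho_0:G\to B_r$. It is irreducible, since an invariant multicurve for $\rho_0$ would let us decrease $r$. On the stabilizer of the multicurve, the collapsing map has kernel $\prod B_{m_i}$, with one factor for each of the $r$ points. It is split by replacing strands with parallel strands, and the splitting acts on the kernel by permuting the factors. So, up to conjugacy, $\rho$ is given by $\rho_0$ and a cocycle $c:G\to\prod B_{m_i}$.

On the stabilizer $G_j$ of the $j$th point, the $j$th component of $c$ is a homomorphism $\rho_j$. Consider the element of $\prod B_{m_i}$ whose component at $hj$ is that of $c(h)$, for each coset representative $h$. Conjugating by its inverse turns $\rho$ into the cabling of $\rho_0$ by the $\rho_j$. Since $m_j<m$, induction gives an iterated cabling of irreducible pieces. The index of each subgroup that occurs is the number of cables in an orbit, so it is at most $m$.

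There are finitely many such subgroups, and Theorem 1.1 applies to each. It remains to discuss a fibered, non-elementary piece. The base orbifold of its pencil is hyperbolic, and a variety has only finitely many pencils of this kind [CSi]. Finite subgroups of $B_{m_j}/Z(B_{m_j})$ have order at most $m$. So $\bar\rho_j$ kills the intersection $N_0$ of all subgroups of index at most $m$ in the fiber group $N$. Since $N$ is finitely generated, $N/N_0$ is finite. The groups $G_j/N_0$ are the required quotients. ∎

*Proof of Corollary 1.3.* A pure braid group fixes every cable, so the first statement follows from the preceding proof. For the second, let $X$ be the space of distinct ordered points $t_1,\dots,t_n\in\mathbb C$, and put $t_{n+1}=\infty$.

*Claim: every nonconstant morphism $u:X\to\mathbb C\setminus\{0,1\}$ is a cross ratio of four of the $t_i$.* Choose a variable on which $u$ depends, and give the others general values. We obtain a rational function of some degree $\delta\ge1$. Its preimage of $\{0,1,\infty\}$ consists of $r$ of the other points. By the Riemann–Hurwitz formula, it has at most $r-\delta-2$ further critical values. These determine the $r$ points up to Möbius transformations and finitely many choices. The $r$ points are general, so $r-3\le r-\delta-2$. Hence $\delta=1$, which proves the claim.

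We now go through the cases of Theorem 1.1. If $\bar\rho$ is elementary, its image is cyclic, since $P_{m+1}$ is torsion free.

If $\bar\rho$ is fibered and not elementary, it kills the fiber group and all torsion in the orbifold group. So it factors through the fundamental group of the base curve, which must be nonabelian. The curve has genus zero because $X$ is rational, so it embeds in $\mathbb C\setminus\{0,1\}$. The claim gives (2).

Suppose finally that $\bar\rho$ is algebraic. Up to complex conjugation, it is the monodromy of an algebraic configuration $\{0,1,\infty,x_1,\dots,x_{m-2}\}$ with $m\ge4$. A cross ratio takes every value in $\mathbb C\setminus\{0,1\}$. So no $x_i$ is constant, and all are cross ratios. Two cross ratios of the same four points agree somewhere on $X$, so the $x_i$ have distinct index sets.

Suppose $x_j$ involves $t_e$ and $x_i$ does not. As a Möbius function of $t_e$, the cross ratio $x_j$ takes the value $x_i$, and it must do so when $t_e$ collides with some other $t_d$. So $x_i$ is obtained from $x_j$ by substituting $t_d$ for $t_e$. In particular, we can normalize $(t_a,t_b,t_c)=(0,1,\infty)$ so that $x_1=t_d$ and $x_2=t_e$.

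Let $x$ be a third coordinate. Suppose it involves an index $h\notin\{a,b,c,d,e\}$. The substitution rule puts its other three indices in $\{a,b,c,d\}\cap\{a,b,c,e\}$, and then gives $x=t_h$. Otherwise $x$ involves $d$ and $e$, and by symmetry we may assume that it omits $b$. It is then a function of $t_d/t_e$. The substitution rule gives both $x=t_d/t_e$ and $x=t_e/t_d$, which is absurd.

So every $x_i$ is one of the normalized points $t_h$. The map $X\to M_{0,m+1}$ is therefore forgetful up to relabeling, which gives (3). ∎
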